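\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\RR{{\mathbb R}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\PP{{\mathbb P}}
\newcommand\EE{{\mathbb E}}
\newcommand\cP{{\mathcal P}}
\newcommand\cR{{\mathcal R}}
\newcommand\cN{{\mathcal N}}
\newcommand\sys{{\rm Sys}}
\newcommand\nue{{\rm NUE}}
\newcommand\Div{{\rm Div}}
\newcommand\dist{{\rm dist}}
\newcommand\area{{\rm Area}}

\begin{document}

\title{Unique ergodicity on fractal sets of parameters and resonant hyperplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider directions on a translation surface and length vectors of interval exchanges. We prove that any measure carried by non uniquely ergodic parameters is, around almost every point, concentrated near a hyperplane at half of the scales. The proportion one half is optimal. It follows that almost every interval exchange is uniquely ergodic for any self-similar measure not carried by a hyperplane, and we prove the same for absolutely friendly measures. Then we extend Masur's dimension bound to fractal sets of parameters and to prescribed diophantine type. In particular, non uniquely ergodic directions of type $\tau$ have dimension at most $1/\tau$. This answers a question of Marchese, Trevi\~no and Weil, and completes their theorem on recurrence in rational billiards. Our tool is a system of resonant hyperplanes, boundedly many for each ball, with an inequality counting the scales at which a parameter is close to one of them.
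\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Unique ergodicity holds for almost every interval exchange \cite{Ma1,Ve1} and for almost every direction on a translation surface \cite{KMS}. In this paper we look at the exceptional parameters from inside sets which are themselves Lebesgue null. In \S~\ref{SecMeasures} we give a geometric constraint on every measure carried by exceptional parameters. In \S~\ref{SecExcursions} we estimate the excursions of Teichm\"uller geodesics chosen according to a fractal measure. In \S~\ref{SecDimension} we bound the dimension of the exceptional parameters inside fractal sets and inside sets of well approximable directions, and in \S~\ref{SecRecurrence} we apply this to recurrence. All these results come from one inequality, which is stated in \S~\ref{SecResonant}.

\medskip

A \emph{translation surface} $X$ is a closed connected surface $S$ with a non-zero holomorphic one-form $dx+i\,dy$, together with a non-empty finite set $\Sigma$ containing the zeros. A \emph{saddle connection} is a straight segment meeting $\Sigma$ exactly at its endpoints, and $\sys(X)$ is the length of the shortest one. The matrices
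$$
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
r_\theta=\begin{pmatrix}\cos\theta&-\sin\theta\\ \sin\theta&\cos\theta\end{pmatrix}
$$
act on translation surfaces through the pair $(dx,dy)$. We treat at once two families $(X_v)_{v\in\Omega}$.

\begin{description}
\item[Directions] Fix $X$, and set $\Omega:=\RR$ and $X_v:=u_vX$. The vertical flow of $X_v$ is the flow on $X$ along the vector $(-v,1)$. If $v=-\tan\theta$, then the ratio $\sys(g_tX_v)/\sys(g_tr_\theta X)$ stays between two positive constants for $t\geq0$. We identify $v$ and $\theta$.
\item[Interval exchanges] Fix an irreducible permutation $\pi$ of $d\geq2$ letters. Let $\Omega$ be the open simplex of length vectors $v\in\RR^d_+$ with sum $1$, and set $b_a:=\pi(a)-a$. Following \cite{Ma1}, concatenate the vectors $(v_a,b_a)$ once in the natural order and once in the order given by $\pi$. The two broken lines bound a polygon. Let $X_v$ be the surface obtained by gluing corresponding sides, with $\Sigma$ the image of the vertices. The first return of its vertical flow to the horizontal diagonal is the interval exchange with data $(\pi,v)$.
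\end{description}

Set $k:=\dim\Omega$. A \emph{hyperplane} is an affine subspace $\Pi$ of dimension $k-1$ in the affine hull of $\Omega$, so it is a point when $k=1$. Its closed $r$-neighborhood is denoted by $\Pi^{(r)}$. Balls are closed, unless stated otherwise.

Let $\nue$ be the set of those $v$ for which the vertical flow of $X_v$ is not uniquely ergodic, and set
$$
\Div:=\{v\ ;\ \sys(g_tX_v)\to0\text{ as }t\to+\infty\},
\qquad
\rho(v):=\limsup_{t\to+\infty}\frac{-\log\sys(g_tX_v)}{t}.
$$
We have $0\leq\rho(v)\leq1$. Masur's criterion \cite{Ma2} says that $\nue\subset\Div$.

\subsection{Measures carried by non uniquely ergodic parameters}\label{SecMeasures}

Minsky and Weiss ask in \cite[\S~1.3]{MW2} which properties of a measure on the space of length vectors guarantee that almost every interval exchange is uniquely ergodic. Their results concern measures carried by certain lines and curves. For directions on a fixed surface, Veech \cite{Ve2} had treated measures satisfying a uniform decay condition. Our first result applies to an arbitrary measure.

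\begin{definition}
A \emph{zoom} on a probability measure $\mu$ on $\Omega$ is a random point $v$ with law $\mu$, together with a refining sequence $(\cP_n)_{n\geq0}$ of countable partitions of the underlying probability space, such that on each atom of $\cP_n$ the point $v$ stays in a ball of radius $2^{-n}$. Let $\mu_n$ be the conditional law of $v$ given $\cP_n$. The scale $n$ is \emph{$\epsilon$-flat} if there is a hyperplane $\Pi$ with
$$
\mu_n\big(\Pi^{(\epsilon 2^{-n})}\big)\geq1-\epsilon.
$$
\end{definition}

The basic example is given by dyadic cubes. Then $\mu_n$ is the normalized restriction of $\mu$ to the cube containing $v$.

\begin{theorem}\label{ThmFlat}
Consider any zoom on any probability measure on $\Omega$, and any $\epsilon>0$. Almost surely on the event $v\in\Div$, and in particular on the event $v\in\nue$, we have
$$
\liminf_{N\to\infty}\frac1N\,\sharp\{n\leq N\ ;\ n\text{ is $\epsilon$-flat}\}\geq\frac12.
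$$
\end{theorem}

No doubling, decay or separation is assumed. This is what allows the following consequences.

\begin{corollary}\label{CorMeasures}
We have $\mu(\Div)=0$, so that $\mu$-almost every parameter is uniquely ergodic, in each of the following cases.
\begin{enumerate}
\item The measure $\mu$ is self-similar, with support in $\Omega$, and is not carried by a hyperplane. Arbitrary overlaps are allowed.
\item The parameters are directions, and $\mu$ is a measure on $[0,1)$ which is invariant and ergodic for $v\mapsto pv\bmod 1$, for some integer $p\geq2$, and has positive entropy.
\end{enumerate}
\end{corollary}

\subsection{Excursions in moduli space for fractal measures}\label{SecExcursions}

Following \cite{KLW,PV}, a probability measure $\mu$ with compact support in $\Omega$ is \emph{absolutely $\alpha$-friendly}, where $\alpha>0$, if there is $C$ such that
$$
\mu\big(B(v,2r)\big)\leq C\mu\big(B(v,r)\big)
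\quad\text{and}\quad
\mu\big(B(v,r)\cap\Pi^{(r')}\big)\leq C(r'/r)^\alpha\mu\big(B(v,r)\big)
$$
for any $v$ in the support, any hyperplane $\Pi$ and any $0<r'\leq r\leq3$. The upper bound on $r$ only affects $C$.

\begin{theorem}\label{ThmNondivergence}
Let $\mu$ be absolutely $\alpha$-friendly. For any $\eta>0$ there is $C$ such that for any $t\geq0$ and $0<\epsilon<1$ we have
$$
\mu\{v\ ;\ \sys(g_tX_v)<\epsilon\}\leq C\epsilon^{2\alpha-\eta}.
$$
In particular $\mu$-almost every $v$ is uniquely ergodic and satisfies
$$
\limsup_{t\to+\infty}\frac{-\log\sys(g_tX_v)}{\log t}\leq\frac1{2\alpha}.
$$
\end{theorem}

For Lebesgue measure on directions we have $\alpha=1$, and $1/2$ is the exact value of the last limit \cite[Equation (1.1)]{MTW}. On a horocycle arc, an estimate of this form is due to Minsky and Weiss \cite{MW1}, with an exponent that deteriorates with the genus. For interval exchanges, Theorem~\ref{ThmNondivergence} is the counterpart of the theorem of Kleinbock, Lindenstrauss and Weiss \cite{KLW} in the absolutely friendly case.

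\subsection{Dimension and diophantine type}\label{SecDimension}

Fix $0<\alpha\leq\delta$. We say that a bounded set $K\subset\Omega$ has \emph{exponents $(\delta,\alpha)$} if there is $C$ such that, for any $0<r'\leq r$, any ball $B$ of radius $r$ and any hyperplane $\Pi$, the sets $K\cap B$ and $K\cap B\cap\Pi^{(r')}$ can be covered respectively by
$$
C(r/r')^{\delta}\qquad\text{and}\qquad C(r/r')^{\delta-\alpha}
$$
balls of radius $r'$. Any bounded set has exponents $(k,1)$. The support of an absolutely $\alpha$-friendly measure which is Ahlfors regular of dimension $\delta$ has exponents $(\delta,\alpha)$. If $k=1$, then $K$ has exponents $(s,s)$ for any $s$ bigger than its Assouad dimension $\dim_AK$. We write $\dim$ for Hausdorff dimension.

\begin{theorem}\label{ThmDimension}
If $K$ has exponents $(\delta,\alpha)$, then for any $0\leq\rho\leq1$ we have
$$
\dim\{v\in K\cap\Div\ ;\ \rho(v)\geq\rho\}\leq\delta-\alpha\cdot\frac{1+\rho}{2}.
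$$
Moreover the packing dimension of $K\cap\Div$ is at most $\delta-\alpha/2$.
\end{theorem}

For $(\delta,\alpha)=(k,1)$ and $\rho=0$, the first inequality is Masur's bound \cite{Ma2}, which was extended in \cite{AAEKMU} to directions diverging on average. It is attained for directions on some surfaces \cite{Che}, and for the order reversing permutations with $d\geq4$ \cite{ChMa}.

For $\tau>2$, let $W^{sc}(\tau)$ be the set of directions $\theta$ such that $|\theta-\theta_\gamma|<|\gamma|^{-\tau}$ for arbitrarily long saddle connections $\gamma$, where $\theta_\gamma$ and $|\gamma|$ are the direction and the length of $\gamma$. Marchese, Trevi\~no and Weil proved that this set has dimension $2/\tau$. In \cite[\S~1.6.3]{MTW} they ask whether the non uniquely ergodic directions of type $\tau$ have strictly smaller dimension. The answer is yes: the dimension is at least halved.

\begin{corollary}\label{CorDirections}
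For any translation surface, any bounded set $K$ of directions and any $\tau>2$ we have
$$
\dim(K\cap\Div)\leq\frac{\dim_AK}{2}
\qquad\text{and}\qquad
\dim\big(K\cap\Div\cap W^{sc}(\tau)\big)\leq\frac{\dim_AK}{\tau}.
$$
In particular $\dim\big(\nue\cap W^{sc}(\tau)\big)\leq1/\tau$.
\end{corollary}

For example, on any surface the non uniquely ergodic directions in the middle third Cantor set have dimension at most $\log2/\log9$. In Appendix~\ref{AppSharp} we show that the bound $1/\tau$ is attained for every $\tau>3$.

\subsection{Recurrence in a rational billiard}\label{SecRecurrence}

Let $\phi^t_\theta$ be the flow in direction $\theta$ on a translation surface $X$. For $p\in X$ set
$$
R_\theta(p,r):=\inf\{t>r\ ;\ \dist(\phi^t_\theta p,p)<r\},
\qquad
\omega_\theta(p):=\liminf_{r\to0}\frac{\log R_\theta(p,r)}{-\log r}.
$$
Let $S_\tau$ be the set of uniquely ergodic directions such that $\omega_\theta=1/(\tau-1)$ almost everywhere. Theorem 1.4 of \cite{MTW}, which is stated for rational billiards and proved for translation flows, gives $\dim S_\tau=2/\tau$ when $2\leq\tau<2/\dim(\nue)$. We remove this restriction.

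\begin{corollary}\label{CorRecurrence}
For any translation surface and any $\tau\geq2$ we have $\dim S_\tau=2/\tau$.
\end{corollary}

\subsection{Resonant hyperplanes}\label{SecResonant}

The scale $2^{-n}$ in $\Omega$ corresponds to the time $t_n:=(n/2)\log2$. Set
$$
h_n(v):=-2\log_2\sys(g_{t_n}X_v).
$$
We have $|h_{n+1}-h_n|\leq1$ and $\rho(v)=\limsup h_n(v)/n$. The functions $h_n$ are bounded from below, uniformly in $n$ and locally uniformly in $v$.

Suppose that a finite set $\cR(B)$ of hyperplanes is attached to each ball $B$ of radius $2^{-n}$, for each $n\geq0$. We say that the scale $n$ is \emph{$L$-resonant} for $v$ if, for every ball $B\ni v$ of radius $2^{-n}$, the point $v$ lies within $2^{-n-L}$ of a hyperplane in $\cR(B)$.

\begin{theorem}\label{ThmResonant}
Any point of $\Omega$ has a relatively compact open neighborhood $U$ for which there exist an integer $M$ and sets $\cR(B)$, each consisting of at most $M$ hyperplanes, with the following property. For any $L\geq1$ and $\eta>0$ there is $H>0$ such that for any $v\in U$ and any integers $0\leq n_0<n_1$ we have
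\begin{align*}
&2\cdot\sharp\{n_0<n\leq n_1\ ;\ n\text{ is $L$-resonant for }v\}\\
&\qquad\geq\sharp\{n_0<n\leq n_1\ ;\ h_n(v)>H\}+h_{n_1}(v)-h_{n_0}(v)-\eta(n_1-n_0)-H.
\end{align*}
\end{theorem}

Informally, while the geodesic is far out in moduli space, the height $h_n$ decreases at unit speed except at resonant scales, where it can increase at most at unit speed. This is the origin of the factor $1/2$.

\subsection{Further comments and questions}

\subsubsection{Origin of the techniques}
Isolated short curves go back to \cite{KMS,Ma2}, and rapidly increasing thresholds indexed by complexity are used in \cite{EM,MW1}. These works use that saddle connections persist along orbits of ${\rm SL}(2,\RR)$. This fails in the simplex of interval exchanges. We replace persistence by the convexity of intersection numbers, a classical fact (compare \cite[Appendix A]{Mi}), and we obtain the hyperplanes by separating convex sets. Looking at a measure through its conditional laws at successive scales follows \cite{HS}. For the space of lattices, dimension bounds for divergent orbits on self-similar sets are due to Khalil \cite{Kh}.

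\subsubsection{Optimality}
The constant $1/2$ in Theorem~\ref{ThmFlat} cannot be replaced by any $c>1/2$. Otherwise, by local entropy averages \cite{HS} for the dyadic zoom, any measure carried by $\nue$ would have dimension at most $k-c$, contradicting \cite{Che,ChMa}. We do not prove that Theorem~\ref{ThmDimension} is sharp for any particular fractal.

\subsubsection{What is not proved}
The other problem raised in \cite{MW2} is the analogue of Mahler's conjecture, namely whether almost every interval exchange on a nondegenerate curve is uniquely ergodic. They prove this under a positivity condition on the velocity of the curve; see also \cite{Fr,Ru}. Our results fall short of that problem. When $k\geq2$, a smooth curve is flat at all small scales, so Theorem~\ref{ThmFlat} gives no information on it. For the same reason we do not treat friendly measures which are not absolutely friendly.

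\subsection{Contents of this paper}
In \S~\ref{SecCurves} we attach hyperplanes to closed curves and we produce isolated curves. In \S~\ref{SecProofResonant} we prove Theorem~\ref{ThmResonant}. In \S~\ref{SecProofFlat} we prove Theorem~\ref{ThmFlat} and Corollary~\ref{CorMeasures}. In \S~\ref{SecProofCovering} we prove Theorems~\ref{ThmNondivergence} and~\ref{ThmDimension}. In \S~\ref{SecProofDirections} we prove Corollaries~\ref{CorDirections} and~\ref{CorRecurrence}. Appendix~\ref{AppSharp} contains the example with dimension $1/\tau$.

\section{Closed curves in a family of translation surfaces}\label{SecCurves}

\subsection{Charts}

Fix $v_0\in\Omega$ and a triangulation of $X_{v_0}$ by saddle connections. For interval exchanges, take a triangulation of the polygon. Let $U$ be an open ball around $v_0$, small enough that $\overline U\subset\Omega$ and that no triangle degenerates for $v\in\overline U$. The horizontal component of each edge is an affine function of $v$, and its vertical component is constant.

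We identify all the surfaces $X_v$, for $v\in\overline U$, with one triangulated surface $S$, by maps which are affine on triangles. The form $dy$ is then independent of $v$. We write $dx_v$ for the horizontal form. By compactness, there is $C_0$ such that on tangent vectors
\begin{equation}\label{EqLipschitz}
|dx_{v'}-dx_v|\leq C_0|v'-v|\big(|dx_v|+|dy|\big)
\qquad\text{for }v,v'\in\overline U.
\end{equation}
Moreover there is a vector $b$ tangent to $\Omega$ such that $X_{v+sb}=u_sX_v$, that is
\begin{equation}\label{EqHorocycle}
dx_{v+sb}=dx_v+s\,dy.
\end{equation}
For directions $b=1$. For interval exchanges $b=(b_a)$, which is tangent to the simplex because $\sum b_a=0$.

\subsection{Lengths}

By a \emph{curve} we mean the free homotopy class in $S\setminus\Sigma$ of a simple closed curve which does not bound a disc containing at most one point of $\Sigma$. Two curves \emph{cross} if they have no disjoint representatives. A family of curves no two of which cross has at most $D$ elements, where $D$ depends only on $(S,\Sigma)$.

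For a path $\gamma$ set
$$
|\gamma|_{n,v}:=2^{n/2}\int_\gamma|dx_v|+2^{-n/2}\int_\gamma|dy|.
$$
This lies between the length of $\gamma$ on $g_{t_n}X_v$ and $\sqrt2$ times that length. For a curve $c$, let $\ell_n(c,v)$, $x_c(v)$ and $y_c$ be the infima of $|\gamma|_{n,v}$, $\int_\gamma|dx_v|$ and $\int_\gamma|dy|$ over the loops $\gamma$ in the class $c$. Note that $y_c$ does not depend on $v$.

We use the following standard fact (see \cite[\S~24]{St} and \cite[\S~2]{DLR}). Any curve has a geodesic representative in $X_v$, which is a limit of loops in its class and is either a regular closed geodesic or a chain of saddle connections. It is also geodesic for any linear image of $X_v$, and it minimizes $\int|p\,dx_v+q\,dy|$ for all $(p,q)\in\RR^2$ at once. It follows that
\begin{equation}\label{EqLength}
\ell_n(c,v)=2^{n/2}x_c(v)+2^{-n/2}y_c.
\end{equation}
By \eqref{EqHorocycle} and the triangle inequality along the geodesic, it also follows that
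\begin{equation}\label{EqChord}
x_c(v)+x_c(v+sb)\geq|s|\,y_c
\qquad\text{whenever }v,\,v+sb\in\overline U.
\end{equation}
Set $K_0:=1+2C_0$. By \eqref{EqLipschitz}, for $n\geq0$ we have
\begin{equation}\label{EqDistortion}
\ell_n(c,v')\leq K_0\,\ell_n(c,v)
\qquad\text{whenever }|v'-v|\leq2^{1-n}.
\end{equation}

Finally set
$$
\ell_n(v):=\inf_c\ell_n(c,v),
\qquad
h^*_n(v):=-2\log_2\ell_n(v).
$$
Any geodesic representative is at least as long as some saddle connection. Conversely, the boundary of a thin neighborhood of a saddle connection contains a curve. Indeed the genus is positive, and a closed saddle connection is not null-homologous. Therefore
\begin{equation}\label{EqSystole}
h_n(v)-3\leq h^*_n(v)\leq h_n(v).
\end{equation}
We also have $|h^*_{n+1}-h^*_n|\leq1$.

\subsection{The hyperplanes of a curve}

Prescribe a weak sign for the horizontal component of each edge of the triangulation. The parameters in $\overline U$ with these signs form a convex set, which we call a \emph{piece} if it is not empty. The pieces are finitely many and cover $\overline U$.

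\begin{lemma}\label{LemConvex}
For any curve $c$, the function $v\mapsto x_c(v)$ is convex on each piece $P$.
\end{lemma}

\begin{proof}
Consider a loop in the class $c$ which is transverse to the edges. Suppose that it enters and leaves a triangle through the same side. We can replace that arc by a segment of the side and push it off, increasing $\int|dx_v|$ by an arbitrarily small amount. Hence $x_c(v)$ is the infimum over loops crossing the reduced cyclic sequence of edges $e_1,\dots,e_m$, which depends only on $c$. We can take these loops straight in each triangle.

Orient $e_i$ so that its horizontal component $\xi_i(v)$ is non-negative on $P$. Let $p_i$ be the horizontal offset of the $i$-th crossing point from the origin of $e_i$. Let $a_i(v)$ be the horizontal displacement from the origin of $e_i$ to that of $e_{i+1}$, inside the triangle crossed between them. Then
$$
x_c(v)=\min\Big\{\sum_{i=1}^m|p_{i+1}-p_i+a_i(v)|\ ;\ 0\leq p_i\leq\xi_i(v)\Big\}.
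$$
The functions $a_i$ and $\xi_i$ are affine. We are thus minimizing in $p$ a convex function of $(v,p)$ over a convex set of pairs $(v,p)$, and the result is convex in $v$.
\end{proof}

\begin{proposition}\label{PropHyperplane}
For any curve $c$ with $y_c>0$ and any piece $P$ there is a hyperplane $\Pi_{c,P}$ such that
$$
\dist(v,\Pi_{c,P})\leq|b|\cdot\frac{x_c(v)}{y_c}
\qquad\text{for any }v\in P.
$$
\end{proposition}

\begin{proof}
Set $g:=x_c/y_c$ and
$$
A^\pm:=\{v\pm sb\ ;\ v\in P,\ s>g(v)\}.
$$
These sets are convex by Lemma~\ref{LemConvex}. They are also disjoint. Indeed, if $v+sb=v'-s'b$ with $s>g(v)$ and $s'>g(v')$, then $v'=v+(s+s')b$, and \eqref{EqChord} gives $g(v)+g(v')\geq s+s'$, a contradiction.

Hence there is a non-constant affine function $f$ which is non-negative on $A^+$ and non-positive on $A^-$. Let $f'$ be its linear part. For $v\in P$ we get
$$
f(v)+g(v)f'(b)\geq0\geq f(v)-g(v)f'(b),
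$$
so that $|f(v)|\leq g(v)\,|f'|\,|b|$. Take $\Pi_{c,P}:=\{f=0\}$.
\end{proof}

\subsection{Isolated curves}

A curve $c$ is \emph{$K$-isolated at $(n,v)$} if any curve $c'$ crossing $c$ satisfies $\ell_n(c',v)>K\ell_n(c,v)$. Three properties are immediate.
\begin{enumerate}
\item[(I1)] Two curves which are $1$-isolated at $(n,v)$ do not cross. Hence there are at most $D$ such curves.
\item[(I2)] A curve which is $K$-isolated at $(n,v)$ is $2^{-|n-m|}K$-isolated at $(m,v)$.
\item[(I3)] A curve which is $K$-isolated at $(n,v)$ is $K_0^{-2}K$-isolated at $(n,v')$ if $|v'-v|\leq2^{1-n}$, by \eqref{EqDistortion}.
\end{enumerate}

Let $N$ be a bound for the length of a strictly increasing chain of isotopy classes of connected, essential, proper subsurfaces of $S\setminus\Sigma$, annuli included. It depends only on $(S,\Sigma)$.

\begin{lemma}\label{LemIsolated}
Let $K_1,\dots,K_N\geq1$, and set $P_1:=4$ and $P_{j+1}:=5K_jP_j$. Assume that
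$$
P_{N+1}\,\ell_n(v)<\sqrt{\area(X_v)}.
$$
Then there are $j\leq N$ and a curve $c$ which is $K_j$-isolated at $(n,v)$ and satisfies $\ell_n(c,v)\leq P_j\,\ell_n(v)$.
\end{lemma}

\begin{proof}
Write $\ell:=\ell_n(v)$ and measure lengths by $|\cdot|_{n,v}$. We build connected unions $\Gamma_j$ of loops in general position, with total length at most $P_j\ell/2$. Let $\Gamma_1$ be a representative of a curve, with length at most $2\ell$.

Given $\Gamma_j$, let $Y_j$ be the union of a thin neighborhood of $\Gamma_j$ with those complementary components which are discs containing at most one point of $\Sigma$.

First, $Y_j$ is not the whole surface. Otherwise $\Gamma_j$ would cut $S$ into discs. On such a disc $dx_v$ has a primitive, so by Stokes' theorem its area is at most the square of its perimeter. The sum of the perimeters is at most $P_j\ell$, so that $\area(X_v)\leq(P_j\ell)^2$, against the assumption.

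Let $c$ be a boundary component of $Y_j$. It is a curve, since $\Gamma_j$ is connected and contains a representative of a curve. It is homotopic to a loop in $\Gamma_j$ using each edge at most twice, so $\ell_n(c,v)\leq P_j\ell$. If $c$ is $K_j$-isolated, we are done.

Otherwise some curve crossing $c$ has a representative of length at most $2K_jP_j\ell$. This representative meets $\Gamma_j$ and is not homotopic into $Y_j$. Add it to $\Gamma_j$ to obtain $\Gamma_{j+1}$. The total length is at most $P_{j+1}\ell/2$, and $Y_{j+1}$ is strictly bigger than $Y_j$. By the definition of $N$, the process stops at some $j\leq N$.
\end{proof}

\section{Counting resonant scales: proof of Theorem \ref{ThmResonant}}\label{SecProofResonant}

\subsection{The resonant hyperplanes}

Let $B$ be a ball of radius $2^{-n}$. Consider the curves $c$ with $y_c>0$ which are $K_0^2$-isolated at $(n,v)$ for some $v\in B\cap U$. By (I3), they are all $1$-isolated at one and the same point of $B\cap U$. By (I1), there are at most $D$ of them. Let $\cR(B)$ be the set of hyperplanes $\Pi_{c,P}$, where $c$ is such a curve and $P$ is any piece. Its cardinality is at most a constant $M$, namely $D$ times the number of pieces.

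\subsection{Choice of the constants}

Fix $L\geq1$ and $0<\eta<1$. Start from $P_1:=4$. For $j=1,\dots,N$, choose successively integers $M_1\leq M_2\leq\dots$ and $R_j$ such that
$$
M_j\geq L+\log_2|b|,\qquad
\eta M_j\geq2+2\log_2P_j,\qquad
R_j\geq\frac{ND(2M_j+1)}{\eta},
$$
and set $K_j:=K_0^2\,2^{R_j}$ and $P_{j+1}:=5K_jP_j$. Choose $H_0\geq0$ such that the assumption of Lemma~\ref{LemIsolated} holds whenever $v\in U$ and $h_n^*(v)>H_0$.

Fix $v\in U$, and drop it from the notation. The \emph{balanced time} of a curve $c$ is
$$
n_c:=\log_2(y_c/x_c)\in[-\infty,+\infty].
$$
Say that $n$ is \emph{critical} if, for some $j\leq N$, there is a curve $c$ which is $K_j$-isolated at time $n$ and satisfies $|n-n_c|\leq M_j$.

\begin{lemma}\label{LemCritical}
The number of critical integers in $(n_0,n_1]$ is at most $\eta(n_1-n_0)+C_1$, where $C_1$ does not depend on $v$, $n_0$ or $n_1$.
\end{lemma}

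\begin{proof}
Fix $j$ and a window of $R_j$ consecutive integers. By (I2), a curve which is $K_j$-isolated at some time in the window is $1$-isolated at the first time of the window. By (I1), there are at most $D$ such curves. Each of them accounts for at most $2M_j+1$ integers. Hence the index $j$ gives at most $D(2M_j+1)\leq\eta R_j/N$ critical integers in the window. Cover $(n_0,n_1]$ by such windows and sum over $j$.
\end{proof}

\begin{lemma}\label{LemTrichotomy}
If $n\geq M_N$ and $h^*_n>H_0$, then at least one of the following holds.
\begin{enumerate}
\item The scale $n$ is $L$-resonant.
\item The integer $n$ is critical.
\item There is $j\leq N$ such that $h^*_n\leq h^*_{n-M_j}-(1-\eta)M_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j$ and $c$ be given by Lemma~\ref{LemIsolated}.

Suppose first that $n_c>n+M_j$, and let $P$ be a piece containing $v$. Since $K_j\geq K_0^2$, the hyperplane $\Pi_{c,P}$ belongs to $\cR(B)$ for any ball $B\ni v$ of radius $2^{-n}$. By Proposition~\ref{PropHyperplane}, its distance to $v$ is at most $|b|\,2^{-n-M_j}\leq2^{-n-L}$. This is case (1).

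If $|n_c-n|\leq M_j$, we are in case (2).

Suppose finally that $n_c<m:=n-M_j$. Then the first term of \eqref{EqLength} is the larger one at time $m$, so that
$$
\ell_m(v)\leq\ell_m(c,v)\leq2\cdot2^{m/2}x_c\leq2^{1-M_j/2}\ell_n(c,v)\leq2^{1-M_j/2}P_j\,\ell_n(v).
$$
Hence $h^*_m\geq h^*_n+M_j-2-2\log_2P_j$, which gives case (3).
\end{proof}

\subsection{End of the proof}

Set $\tilde h_n:=\max\{h_n^*,H_0\}$. We walk down from $n_1$, and we stop at the first position smaller than $n_0+M_N$. From a position $n\geq n_0+M_N$ we move to $n'$ as follows.
\begin{itemize}
\item If $h^*_n\leq H_0$, take $n':=n-1$. Then $\tilde h_n-\tilde h_{n'}\leq0$.
\item Otherwise, if $n$ is $L$-resonant or critical, take $n':=n-1$. Then $\tilde h_n-\tilde h_{n'}\leq1$.
\item Otherwise take $n':=n-M_j$, with $j$ as in Lemma~\ref{LemTrichotomy}(3). Then $\tilde h_n-\tilde h_{n'}\leq-(1-\eta)M_j$.
\end{itemize}
All positions lie in $[n_0,n_1]$. Let $E$ be the number of steps of the second kind, and let $F$ be the total length of the steps of the third kind. Summing along the walk, and using $|\tilde h_{n+1}-\tilde h_n|\leq1$ on the part which remains, we get
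$$
\tilde h_{n_1}-\tilde h_{n_0}\leq E-F+\eta(n_1-n_0)+M_N.
$$
Let $G$ be the number of $n\in(n_0,n_1]$ with $h^*_n>H_0$. Each such $n$ lies in a step of the second or third kind, or in the part which remains. Therefore $G\leq E+F+M_N$, and
$$
G+\tilde h_{n_1}-\tilde h_{n_0}\leq2E+\eta(n_1-n_0)+2M_N.
$$
By Lemma~\ref{LemCritical}, the number $E$ exceeds the number of $L$-resonant scales in $(n_0,n_1]$ by at most $\eta(n_1-n_0)+C_1$.

Finally, $\tilde h_n-h_n$ is bounded uniformly in $n$ and in $v\in U$, by \eqref{EqSystole} and the lower bound on $h_n$. Moreover $h_n>H_0+3$ implies $h^*_n>H_0$. For $H$ big enough we obtain the inequality of Theorem~\ref{ThmResonant} with $3\eta$ in place of $\eta$. The theorem is proved. \qed

\section{Flat scales of a measure: proof of Theorem \ref{ThmFlat}}\label{SecProofFlat}

\subsection{From resonant scales to flat scales}

Attach to each atom of $\cP_n$ a ball of radius $2^{-n}$ containing the corresponding values of $v$, and let $B_n$ be the resulting random ball. Almost surely some $B_n$ lies in a neighborhood $U$ as in Theorem~\ref{ThmResonant}. There are only countably many atoms, so after conditioning on one of them we can assume that $v\in U$.

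By Theorem~\ref{ThmResonant}, if $v\in\Div$ then for any $L$ the $L$-resonant scales have lower density at least $1/2$. Fix $\epsilon$ and an integer $L_0\geq1$ with $3\cdot2^{-L_0}\leq\epsilon$.

For $n\geq0$ and $\Pi\in\cR(B_n)$, let $\sigma=\sigma(n,\Pi)$ be the first $j\geq0$ such that $B_{n+j}$ is not contained in $\Pi^{(3\cdot2^{-n-j})}$, with $\sigma=\infty$ if there is none. The event $j<\sigma$ is measurable for $\cP_{n+j}$.

Suppose that $j<\sigma$ and that $n+j$ is not $\epsilon$-flat. Then, with conditional probability at least $\epsilon$ given $\cP_{n+j}$, we have $\dist(v,\Pi)>\epsilon2^{-n-j}$, which forces $\sigma\leq j+L_0$. At most $L_0$ integers $j$ satisfy $j<\sigma\leq j+L_0$. Therefore
$$
\EE\big[\,\sharp\{0\leq j<\sigma\ ;\ n+j\text{ is not $\epsilon$-flat}\}\ \big|\ \cP_n\big]\leq\frac{L_0}{\epsilon}.
$$
Fix an integer $L\geq1$ and set
$$
Z_n:=\sum_{\Pi\in\cR(B_n)}\sharp\big\{0\leq j<\min\{\sigma(n,\Pi),L\}\ ;\ n+j\text{ is not $\epsilon$-flat}\big\}.
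$$
The variable $Z_n$ is bounded and measurable for $\cP_{n+L}$, and $\EE[Z_n|\cP_n]\leq ML_0/\epsilon$. Apply the strong law for bounded martingale differences along each residue class modulo $L$. Almost surely we get
$$
\limsup_{T\to\infty}\frac1T\sum_{n\leq T}Z_n\leq\frac{ML_0}{\epsilon}.
$$

If $n$ is $L$-resonant, then some $\Pi\in\cR(B_n)$ is within $2^{-n-L}$ of $v$, and for this hyperplane $\sigma(n,\Pi)>L$. Hence $[n,n+L)$ contains at least $L-Z_n$ scales which are $\epsilon$-flat. Each scale belongs to at most $L$ of these intervals, so that
$$
L\cdot\sharp\{n\leq T+L\ ;\ n\text{ is $\epsilon$-flat}\}\geq L\cdot\sharp\{n\leq T\ ;\ n\text{ is $L$-resonant}\}-\sum_{n\leq T}Z_n.
$$
Thus, almost surely on $v\in\Div$, the $\epsilon$-flat scales have lower density at least $1/2-ML_0/(\epsilon L)$. Let $L\to\infty$. \qed

\subsection{Proof of Corollary \ref{CorMeasures}}

\subsubsection{Self-similar measures}
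Write $\mu=\sum_ip_i(\varphi_i)_*\mu$ for a finite family of contracting similarities. Let $v$ be the point coded by a sequence of independent indices with law $(p_i)$. Let $\cP_n$ be the partition according to the shortest initial word $w$ for which $\varphi_w({\rm supp}\,\mu)$ has diameter at most $2^{-n}$. Then $\mu_n=(\varphi_w)_*\mu$, and the ratio of $\varphi_w$ is at least $c2^{-n}$ for some constant $c>0$.

If some scale is $\epsilon$-flat, then $\mu(\Pi^{(\epsilon/c)})\geq1-\epsilon$ for some hyperplane $\Pi$. If this happened for arbitrarily small $\epsilon$, then by compactness $\mu$ would be carried by a hyperplane. Hence for small $\epsilon$ no scale is $\epsilon$-flat, and Theorem~\ref{ThmFlat} gives $\mu(\Div)=0$.

\subsubsection{Invariant measures}
Extend the digits of $v$ in base $p$ to a two-sided stationary ergodic sequence $(a_i)_{i\in\ZZ}$, with $v=\sum_{i\geq1}a_ip^{-i}$. Let $q(n)$ be the least integer with $p^{-q(n)}\leq2^{-n}$, and let $\cP_n$ be generated by the first $q(n)$ digits.

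Fix $m\geq1$. Let $F_q$ be the largest conditional probability of a value of the word $a_1\dots a_m$, given $a_{-q+1},\dots,a_0$. By martingale convergence, $F_q$ converges almost surely to the analogous quantity $F_\infty$, given the whole past. Since the entropy is positive, the conditional Shannon--McMillan--Breiman theorem shows that the law of the future given the past has almost surely no atoms. We can therefore choose $m$ with $\PP(F_\infty\geq1/8)<1/4$, and then $q_0$ with
$$
\PP\Big(\sup_{q\geq q_0}F_q\geq1/8\Big)<1/4.
$$

Take $\epsilon:=p^{-m-1}$. If $n$ is $\epsilon$-flat, then at most four cylinders of generation $q(n)+m$ carry half of $\mu_n$. Hence $F_{q(n)}\geq1/8$ for the sequence shifted $q(n)$ times. By the ergodic theorem, the integers $q$ with this property have upper density less than $1/4$. Each $q$ equals $q(n)$ for at most $2\log_2p$ values of $n$, and $q(n)\sim n/\log_2p$. Thus the $\epsilon$-flat scales have upper density less than $1/2$, and Theorem~\ref{ThmFlat} gives $\mu(\Div)=0$. \qed

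\section{Coverings: proof of Theorems \ref{ThmNondivergence} and \ref{ThmDimension}}\label{SecProofCovering}

Both statements are local, so we fix $U$ as in Theorem~\ref{ThmResonant}. We attach to a set $K\subset U$ a weight $w(z,n)$, defined for $z\in K$ and $n\geq0$.
\begin{itemize}
\item For Theorem~\ref{ThmNondivergence}, set $K:=U\cap{\rm supp}\,\mu$ and $w(z,n):=\mu\big(B(z,2^{-n})\big)$.
\item For Theorem~\ref{ThmDimension}, replace $K$ by $K\cap U$ and set $w(z,n):=2^{-\delta n}$.
\end{itemize}
Let $\cN_n$ be a maximal $2^{-n}$-separated subset of $K$. The balls of radius $2^{-n}$ centered on $\cN_n$ cover $K$ and have bounded overlap. In both cases the assumptions give a constant $A\geq1$ such that $\sum_{z\in\cN_n}w(z,n)\leq A$ for any $n$, and such that for any $n$, any $L\geq1$, any $z\in K$ and any hyperplane $\Pi$ we have
\begin{align}
\sum_{z'\in\cN_{n+L}\cap B(z,2^{1-n})}w(z',n+L)&\leq A\,w(z,n),\label{EqAll}\\
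\sum_{z'\in\cN_{n+L}\cap B(z,2^{1-n})\cap\Pi^{(2^{1-n-L})}}w(z',n+L)&\leq A\,2^{-\alpha L}w(z,n).\label{EqSlab}
\end{align}

\subsection{A covering lemma}

\begin{lemma}\label{LemCover}
For any $\eta>0$ there are $L$ and $C$ such that the following holds for any $n_0<n_1$ and any $m\geq0$. The points of $K$ with at least $m$ scales in $(n_0,n_1]$ which are $L$-resonant can be covered by balls $B(z,2^{-n})$, with $z\in K$ and $n_1-L<n\leq n_1$, whose weights $w(z,n)$ have sum at most
$$
C\,2^{\eta(n_1-n_0)-\alpha m}.
$$
\end{lemma}

\begin{proof}
Choose an integer $L$ with $2AM\leq2^{\eta L}$. We can assume $n_1-n_0\geq L$, since otherwise either the set is empty or $m\leq L$, and then it suffices to use $\cN_{n_1}$.

For $v\in K$ pick $z_n\in\cN_n$ with $|v-z_n|\leq2^{-n}$. Then $z_{n+L}\in B(z_n,2^{1-n})$. If $n$ is $L$-resonant for $v$, then $z_{n+L}$ is moreover within $2^{1-n-L}$ of one of the at most $M$ hyperplanes in $\cR\big(B(z_n,2^{-n})\big)$.

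For $r\in(n_0,n_0+L]$, let $q=q(r)$ be the integer such that $n_1-L<r+qL\leq n_1$. If $v$ is as in the statement, then for some $r$ at least $(m-L)/L$ of the scales $r,r+L,\dots,r+(q-1)L$ are $L$-resonant for $v$.

Fix $r$, and fix which of these $q$ scales are resonant. Apply \eqref{EqSlab} at the resonant ones and \eqref{EqAll} at the others. The total weight of the possible points $z_{r+qL}$ is at most $A\,(AM)^q\,2^{-\alpha(m-L)}$. There are $L$ choices for $r$ and at most $2^q$ choices for the resonant scales. Since $qL\leq n_1-n_0$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{ThmNondivergence}}

Fix $\eta>0$ small enough that $\eta':=\eta(1+\alpha/2)<\alpha/2$. Take $L$ from Lemma~\ref{LemCover}, and then $H$ from Theorem~\ref{ThmResonant}. We can increase $H$ so that $h_0\leq H$ on $U$.

Suppose that $h_n(v)\geq H+u$, where $u\geq1$. Let $n_0<n$ be the last time before $n$ with $h_{n_0}(v)\leq H$, and set $l:=n-n_0$. Then $l\geq u$. By Theorem~\ref{ThmResonant}, the interval $(n_0,n]$ contains at least $\big((1-\eta)l+u-H\big)/2$ scales which are $L$-resonant. Summing the bound of Lemma~\ref{LemCover} over $l$, we get
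$$
\mu\{v\in U\ ;\ h_n(v)\geq H+u\}\leq C\sum_{l\geq u}2^{-\alpha u/2-(\alpha/2-\eta')l}\leq C'\,2^{-(\alpha-\eta')u}.
$$
The condition $\sys(g_{t_n}X_v)<\epsilon$ means $h_n(v)>2\log_2(1/\epsilon)$. Any $t\geq0$ is at bounded distance from some $t_n$, and $\eta'$ is arbitrarily small. The first inequality of the theorem follows.

Fatou's lemma now gives $\mu(\Div)\leq C\epsilon^{2\alpha-\eta}$ for any $\epsilon$, so that $\mu(\Div)=0$. The logarithmic bound follows from the Borel--Cantelli lemma at the times $t_n$, with $\epsilon=n^{-(1+\eta)/(2\alpha-\eta)}$. \qed

\subsection{Proof of Theorem \ref{ThmDimension}}

Fix $\eta>0$ and take $L$ from Lemma~\ref{LemCover}. Let $E_n$ be the set of points of $K$ having at least $(1+\rho-3\eta)n/2$ scales in $(0,n]$ which are $L$-resonant.

Let $v\in K\cap\Div$ satisfy $\rho(v)\geq\rho$. Then $h_j(v)>H$ for all large $j$, and $h_n(v)\geq(\rho-\eta)n$ for infinitely many $n$. By Theorem~\ref{ThmResonant} with $n_0=0$, we have $v\in E_n$ for infinitely many $n$. If $\rho=0$, then $v\in E_n$ for all large $n$.

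By Lemma~\ref{LemCover}, the set $E_n$ is covered by at most $C2^{sn}$ balls of radius $2^{L-n}$, where
$$
s:=\delta-\alpha\cdot\frac{1+\rho}2+\eta\Big(1+\frac{3\alpha}2\Big).
$$
Therefore $\limsup E_n$ has Hausdorff dimension at most $s$. Also $\liminf E_n$ is a countable union of sets of upper box dimension at most $s$, so its packing dimension is at most $s$. Let $\eta\to0$. \qed

\section{Diophantine type and recurrence}\label{SecProofDirections}

\subsection{Proof of Corollary \ref{CorDirections}}

Let $\theta\in W^{sc}(\tau)$, and let $\gamma$ be a long saddle connection with $|\theta-\theta_\gamma|<|\gamma|^{-\tau}$. Define $t$ by $e^{2t}=|\gamma|^\tau$. Both components of $\gamma$ on $g_tr_\theta X$ are at most
$$
|\gamma|^{1-\tau/2}=e^{-(1-2/\tau)t}.
$$
Hence $\rho(\theta)\geq1-2/\tau$. For any $s>\dim_AK$, apply Theorem~\ref{ThmDimension} with exponents $(s,s)$, first with $\rho=0$ and then with $\rho=1-2/\tau$. The bounds are respectively $s/2$ and $s/\tau$. \qed

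\subsection{Proof of Corollary \ref{CorRecurrence}}

The case $\tau=2$ is contained in \cite[Theorem 1.4]{MTW}, so let $\tau>2$. Let $W^{cyl}(\tau)\subset W^{sc}(\tau)$ be the analogous set defined in \cite{MTW} using the cylinders whose area exceeds a fixed positive fraction of the total. Let $\mathcal H^s$ denote the Hausdorff measure. We use three results from that paper, the last two for directions without saddle connections.
\begin{enumerate}
\item We have $\mathcal H^{2/\tau}(W^{cyl}(\tau))=\infty$, and $\mathcal H^s(W^{sc}(\tau'))=0$ for $\tau'>2$ and $s>2/\tau'$ \cite[Theorem 6.1]{MTW}.
\item If $\tau'>2$ and $\omega_\theta(p)<1/(\tau'-1)$ for some $p$, then $\theta\in W^{sc}(\tau')$ \cite[Lemma 7.2]{MTW}.
\item If $\theta\in W^{cyl}(\tau)$ is uniquely ergodic, then $\omega_\theta\leq1/(\tau-1)$ almost everywhere \cite[Lemma 7.3]{MTW}.
\end{enumerate}
A direction outside $\Div$ is uniquely ergodic and has no saddle connection. By (2) and (3), we have
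$$
S_\tau\supset W^{cyl}(\tau)\setminus\Big(\Div\cup\bigcup_{\tau'>\tau}W^{sc}(\tau')\Big).
$$
By Corollary~\ref{CorDirections}, the set $W^{cyl}(\tau)\cap\Div$ has dimension at most $1/\tau$, so it is null for $\mathcal H^{2/\tau}$. By (1), so is the union over $\tau'>\tau$. Hence $\mathcal H^{2/\tau}(S_\tau)=\infty$.

Conversely, if $2<\tau'<\tau$ then by (2) the set $S_\tau$ is contained in $W^{sc}(\tau')$, up to countably many directions. By (1), we get $\dim S_\tau\leq2/\tau$. \qed

\appendix

\section{The bound $1/\tau$ is attained}\label{AppSharp}

We adapt the Cantor sets of Cheung \cite{Che}. Let $\lambda\in(0,1)$ be a quadratic irrational. Let $X$ be obtained by gluing two copies of $\RR^2/\ZZ^2$ along a horizontal slit of length $\lambda$. A \emph{separating slit} is a vector $w=(\lambda+m,n)$ with $m,n$ even and $n>0$. It is the holonomy of a saddle connection. Set $s(w):=(\lambda+m)/n$.

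We use the following criterion \cite[\S~2]{CHM}. Let $(w_j)$ be separating slits of increasing length such that $w_{j+1}=w_j+2z_j$, where the $z_j\in\ZZ^2$ are primitive, $|w_j\times z_j|<1/2$ and $\sum_j|w_j\times z_j|<\infty$. Then the directions of the $w_j$ converge to a non ergodic direction.

\begin{proposition}
On this surface, $\dim\big(\nue\cap W^{sc}(\tau)\big)=1/\tau$ for any $\tau>3$.
\end{proposition}

\begin{proof}
The upper bound is Corollary~\ref{CorDirections}. For the lower bound, fix a large integer $R_0$ and set
$$
R_{j+1}:=R_j^{\tau-1},\qquad\delta_j:=1/\log R_j.
$$
We build generations of separating slits, those of generation $j$ having $2R_j\leq n\leq5R_j$. Generation $0$ consists of $(\lambda,2R_0)$. The children of a slit $w$ of generation $j$ are the slits $w+2z$, where $z=(p,q)$ is primitive and
$$
R_{j+1}\leq q\leq2R_{j+1},\qquad|w\times z|\leq\delta_j.
$$

We first count the children. Consider the lattice of vectors $(q/R_{j+1},(w\times z)/\delta_j)$ for $z\in\ZZ^2$. Its covolume is $n/(\delta_jR_{j+1})$. Since $\lambda$ is badly approximable, $|q|\cdot|w\times z|$ is bounded below for $q\neq0$. Hence the first minimum $\kappa_1$ of the lattice is at least a constant times $(\delta_jR_{j+1})^{-1/2}$, and the second minimum is
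$$
\kappa_2=O\big(R_j(\delta_jR_{j+1})^{-1/2}\big).
$$
As $\tau>3$, the product $\kappa_2\log(1/\kappa_1)$ is small. M\"obius inversion counts the primitive vectors in $[1,2]\times[-1,1]$ with relative error $O(\kappa_2\log(1/\kappa_1))$. Thus $w$ has at least
$$
m_{j+1}:=c\,\delta_jR_j^{\tau-2}
$$
children, for some constant $c>0$.

A child $w'=w+2z$ satisfies
$$
|s(w')-s(w)|\leq\frac{\delta_jR_j^{-\tau}}2
\qquad\text{and}\qquad
\Big|s(w')-\frac pq\Big|\leq\frac{\delta_j}{2R_{j+1}^2}.
$$
Attach to each slit $w$ of generation $j$ the closed interval with center $s(w)$ and radius $R_j^{-\tau}$. By the first inequality, the intervals of the children lie in that of the parent. By the second, since distinct fractions $p/q$ are at least $1/(4R_{j+1}^2)$ apart, they are separated by gaps of at least $\epsilon_{j+1}:=1/(10R_{j+1}^2)$. By \cite[Example 4.6]{Fa}, the resulting Cantor set has dimension at least
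$$
\liminf_{j\to\infty}\frac{\log(m_1\cdots m_j)}{-\log(m_{j+1}\epsilon_{j+1})}
=\lim_{j\to\infty}\frac{(1+o(1))\log R_j}{(\tau+o(1))\log R_j}=\frac1\tau.
$$

Any point $s$ of this Cantor set is the limit of $s(w_j)$ along a line of descent. Since $\sum\delta_j<\infty$, the corresponding direction is not ergodic. Moreover $|s-s(w_j)|\leq\delta_jR_j^{-\tau}$, while $|w_j|=O(R_j)$ and $\delta_j\to0$. Hence this direction belongs to $W^{sc}(\tau)$.
\end{proof}

\end{document}
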